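\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\surp}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\CP}{\mathcal{CP}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\PSD}{\mathcal{PSD}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{MaxCut, the smallest eigenvalue, and three cones of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
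The \emph{surplus} of a graph with $m$ edges is the size of its maximum cut minus $m/2$. Suppose that we know, approximately, the matrix $Q$ of the proportions of edges between the parts of some vertex partition. We determine the smallest possible surplus for every $Q$. It is
$$\begin{cases}
\Theta(m^{1/2}) & \mbox{if $Q$ is completely positive,}\\
\Theta(m^{2/3}) & \mbox{else, if $Q$ is a limit of completely positive semidefinite matrices,}\\
\Theta(m^{3/4}) & \mbox{else, if $Q$ is positive semidefinite,}\\
\Theta(m) & \mbox{otherwise.}
\end{cases}$$
All four cases occur for partitions into five parts, and no algorithm computes the exponent from $Q$. There is a parallel classification for the smallest eigenvalue.

The main ingredient is a sharp inverse theorem, valid at all densities: a graph of surplus $o(m^{2/3})$ is within $o(m)$ in cut norm of a weighted union of large cliques. The same method shows that an $n$-vertex graph of positive discrepancy $o(n^{4/3})$ is close to a join of quasirandom graphs, where the exponent $4/3$ is again optimal.
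\end{abstract}

\section{Introduction}

Inverse problems in extremal graph theory ask what a graph must look like if one of its parameters is unusually small. We study this question for the maximum cut and two closely related parameters, the smallest eigenvalue and the positive discrepancy.

Let $G$ be a graph with $n$ vertices, $m\geq 1$ edges, average degree $d$ and adjacency eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. The \emph{surplus} $\surp(G)$ is the maximum size of a cut minus $m/2$. Edwards \cite{Edwards} proved that $\surp(G)=\Omega(m^{1/2})$, and cliques attain this order. Dense random graphs have surplus $\Theta(m^{3/4})$. Examples between these two values are hard to come by.

R\"aty, Sudakov and Tomon \cite{RST} explored this range through the \emph{positive discrepancy}
$$\disc^+(G)=\max_{U\subset V(G)} e(G[U])-p\binom{|U|}{2},\qquad p=m\Big/\binom n2,$$
which controls the surplus of the complement of $G$. They drew attention to two families of dense graphs. A construction of de Caen \cite{deCaen} gives quasirandom graphs of density $1/2+o(1)$ and surplus $O(n^{5/4})$. Strongly regular graphs with Denniston parameters \cite{DHJP,Denniston} give densities strictly between $1/2$ and $1$ and surplus $O(n^{4/3})$. It was conjectured in \cite{RST} that both families are extremal, and this is now known. Following \cite{BHT,Zhang,JMTZ,JTY}, Yip \cite{Yip} proved that a graph of surplus $o(n^{5/4})$ is $o(n^2)$ edits from a disjoint union of cliques. Xu and Zhou \cite{XZ} independently proved the corresponding statement for positive discrepancy. Janzer, Tomon and Yip \cite{JTY} proved that $\disc^+(G)=\Omega_\eps(d^{1/3}n)$ for $1\leq d\leq(1/2-\eps)n$.

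By de Caen's example, a description by disjoint cliques cannot hold beyond $n^{5/4}$. This leaves a basic question. Which structures can a graph have if its surplus lies anywhere between that of a clique and that of a random graph?

\subsection{Our results}

We answer this question for the structure seen by a partition into a bounded number of parts. For $U,U'\subset V(G)$, let $e(U,U')$ be the number of ordered pairs $(x,y)\in U\times U'$ with $xy\in E(G)$. A \emph{profile} is a symmetric $k\times k$ matrix whose entries are nonnegative and sum to $1$. We say that $G$ \emph{has profile} $Q$ if some partition $V(G)=V_1\cup\dots\cup V_k$ satisfies $e(V_a,V_b)=2mQ_{ab}$ for all $a,b$. Distances between profiles are measured in the entrywise $\ell_1$-norm. Let $f_{Q,\eps}(m)$ be the minimum surplus of a graph with $m$ edges that has a profile within $\eps$ of $Q$.

The answer involves three closed convex cones $\CP\subset\CS\subset\PSD$ of $k\times k$ matrices.
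\begin{itemize}
\item $\CP$ consists of the \emph{completely positive} matrices, that is, the sums of matrices $vv^T$ with $v\geq0$.
\item $\CS$ is the closure of the set of \emph{completely positive semidefinite} matrices, that is, the matrices $(\tr(X_aX_b))_{a,b}$ with $X_1,\dots,X_k$ positive semidefinite of any common size.
\item $\PSD$ consists of the positive semidefinite matrices.
\end{itemize}
The middle cone was introduced by Laurent and Piovesan \cite{LP} to study quantum graph parameters.

\begin{theorem}\label{thm:main}
For every profile $Q$ there exists $\eps_0>0$ such that for every fixed $\eps\in(0,\eps_0)$, we have $f_{Q,\eps}(m)=\Theta(m^{\alpha(Q)})$ as $m\to\infty$, where
$$\alpha(Q)=\begin{cases}
1/2&\mbox{if }Q\in\CP,\\
2/3&\mbox{if }Q\in\CS\setminus\CP,\\
3/4&\mbox{if }Q\in\PSD\setminus\CS,\\
1&\mbox{if }Q\notin\PSD.
\end{cases}$$
\end{theorem}

No assumption is made on the density or the degrees. The heart of the theorem is the exponent $2/3$. The upper bound comes from a construction over fields of characteristic two, which approximates every profile in $\CS$ by dense graphs with $|\lambda_n|=O(n^{1/3})$. The lower bound comes from the following inverse theorem. For $K\subset V(G)$, let $e_K(U,U')$ denote the value of $e(U,U')$ in the complete graph on $K$.

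\begin{theorem}\label{thm:inverse}
For every integer $r\geq2$ and every $\eps>0$ there exists $\delta>0$ such that the following holds. If $\surp(G)\leq\delta m^{2/3}$ or $|\lambda_n|\leq\delta d^{1/3}$, then the $r$-element sets $K\subset V(G)$ can be given weights $w_K\geq0$ such that
$$\Big|e(U,U')-\sum_K w_K\,e_K(U,U')\Big|\leq\eps m\qquad\mbox{for all }U,U'\subset V(G).$$
\end{theorem}

The sets $K$ need not span cliques of $G$. Both thresholds are optimal up to a constant factor when $r$ is large and $\eps$ is small. Indeed, the conclusion forces every profile of $G$ to be close to $\CP$, so it fails for our construction applied to any $Q\in\CS\setminus\CP$.

\subsection{Two consequences}

All four exponents appear in a single concrete problem. Every graph has a bipartite subgraph containing half of its edges. Suppose that a larger proportion of the edges can be mapped homomorphically to the pentagon $C_5$. How large a cut does this force? Let $g_\beta(m)$ be the minimum surplus of a graph with $m$ edges in which some subgraph with at least $\beta m$ edges has a homomorphism to $C_5$.

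\begin{corollary}\label{cor:pentagon}
There is a constant $\beta_0$ with $\frac{3+\sqrt5}{10}\leq\beta_0<1-\frac1{\sqrt5}$ such that
$$g_\beta(m)=\begin{cases}
\Theta(m^{1/2})&\mbox{if }0\leq\beta\leq 1/2,\\
\Theta(m^{2/3})&\mbox{if }1/2<\beta<\beta_0,\\
\Theta(m^{3/4})&\mbox{if }\beta_0<\beta<1-1/\sqrt5,\\
\Theta(m)&\mbox{if }1-1/\sqrt5<\beta\leq1.
\end{cases}$$
\end{corollary}

The cone $\CS$ is known to encode quantum correlations \cite{SV}. Together with the theorem of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}, this shows that the criterion in Theorem \ref{thm:main} cannot be replaced by an effective one.

\begin{corollary}\label{cor:undecidable}
No algorithm computes the exponent $\alpha(Q)$ from a rational profile $Q$.
\end{corollary}

\subsection{Dense graphs and positive discrepancy}

For dense graphs, we can say more than Theorem \ref{thm:inverse}. Below $n^{4/3}$, the graph falls apart into quasirandom pieces, each of which is almost complete or has density at most $1/2+o(1)$.

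\begin{theorem}\label{thm:dense}
For every $\eps>0$ there exists $\delta>0$ such that the following holds for all large $n$. If $\surp(G)\leq\delta n^{4/3}$, then there are a partition $V(G)=V_1\cup\dots\cup V_k$ with $k\leq1+2/\eps$ and numbers $p_1,\dots,p_k\in[0,\frac12]\cup\{1\}$ such that
$$\Big|e(U,U')-\sum_{i=1}^k p_i|U\cap V_i||U'\cap V_i|\Big|\leq\eps n^2\qquad\mbox{for all }U,U'\subset V(G).$$
The same conclusion holds for the complement of $G$ if $\disc^+(G)\leq\delta n^{4/3}$, or if $G$ is regular and $\lambda_2\leq\delta n^{1/3}$. For small $\eps$, each of these statements is false if $\delta$ is replaced by a large constant.
\end{theorem}

This carries the structure theory of \cite{JMTZ,XZ,Yip} from $n^{5/4}$ to $n^{4/3}$, with quasirandom pieces in place of cliques. It also explains the role of the density $1/2$ in \cite{JTY,RST}: a regular graph of the above form has density close to $1$ or at most about $1/2$.

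\subsection{The smallest eigenvalue}

The same three cones determine how close to zero $\lambda_n$ can be in terms of the average degree. The possible orders are $1$, $d^{1/3}$, $d^{1/2}$ and $d$.

\begin{theorem}\label{thm:eigen}
For every profile $Q$ there exists $\eps_0>0$ such that the following holds for every fixed $\eps\in(0,\eps_0)$. Every graph with a profile within $\eps$ of $Q$ satisfies $|\lambda_n|=\Omega(d^{2\alpha(Q)-1})$, and this order is attained by such graphs with arbitrarily large $d$.
\end{theorem}

In particular, a profile forces the Alon--Boppana order $|\lambda_n|=\Omega(\sqrt d)$ exactly when it lies outside $\CS$.

\bigskip
\noindent\textbf{Organization.} Section \ref{sect:prelim} contains notation and simple facts. In Section \ref{sect:sdp}, we approximate a graph of small surplus by a positive semidefinite matrix. Theorem \ref{thm:inverse} is proved in Section \ref{sect:inverse}, and the matching construction is given in Section \ref{sect:construction}. In Section \ref{sect:four}, we deduce Theorems \ref{thm:main} and \ref{thm:eigen} and the two corollaries. Section \ref{sect:dense} treats dense graphs. We close with some open problems.

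\section{Preliminaries}\label{sect:prelim}

\subsection{Matrix notation}

For real vectors, matrices and tensors, $\langle\cdot,\cdot\rangle$ is the entrywise inner product and $\|\cdot\|$ is the corresponding norm. For matrices this is the Frobenius norm. The operator norm is $\|\cdot\|_{\mathrm{op}}$. A linear map $C$ is a \emph{contraction} if $\|C\|_{\mathrm{op}}\leq1$, and an \emph{isometry} if $C^TC=I$. We write $J$ for the all-one matrix and $X\succeq Y$ if $X-Y$ is positive semidefinite. A symmetric matrix $X$ is \emph{semidefinite} if $X\succeq0$ or $-X\succeq0$. The entrywise product is denoted by $X\circ Y$. By the Schur product theorem, $X,Y\succeq0$ implies $X\circ Y\succeq0$.

\subsection{Surplus}

Throughout, $V=V(G)$ and $A$ is the adjacency matrix of $G$. Since $\phi^TA\phi$ is affine in each coordinate of $\phi$, we have
\begin{equation}\label{eq:surplus}
4\surp(G)=\max_{\phi\in\{-1,1\}^V}(-\phi^TA\phi)=\max_{\phi\in[-1,1]^V}(-\phi^TA\phi)\leq|\lambda_n|n.
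\end{equation}
For upper bounds, it is enough to treat a sparse sequence of values of $m$.

\begin{lemma}\label{lemma:padding}
Let $\alpha>0$, and let $G_t$ be graphs with $m_t$ edges, where $m_t\to\infty$ and $m_{t+1}=O(m_t)$. If each $G_t$ has a profile within $\eps/2$ of $Q$ and $\surp(G_t)=O(m_t^\alpha)$, then $f_{Q,\eps}(m)=O(m^\alpha)$.
\end{lemma}

\begin{proof}
Build a graph with $m$ edges by repeatedly adding a disjoint copy of the largest $G_t$ that fits, and finish with a matching of bounded size. The number of missing edges decreases geometrically, and the surplus is additive over disjoint unions. So the total surplus is $O(m^\alpha)$. Profiles of the pieces combine convexly, so the graph has a profile within $\eps/2+O(1/m)$ of $Q$.
\end{proof}

\section{Semidefinite programming}\label{sect:sdp}

The standard semidefinite relaxation of the surplus may lose a logarithmic factor. We avoid this loss by keeping a quadratic error term in the Goemans--Williamson rounding \cite{GW}. This idea appears in \cite{BHT}, and the next lemma is a variant of a lemma of Xu and Zhou \cite{XZ}.

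\begin{lemma}\label{lemma:certificate}
There are a diagonal matrix $\Lambda\succeq0$ and a symmetric matrix $Y$ with entries in $[-1,1]$ such that
$$A+2A\circ Y+\Lambda\succeq0\qquad\mbox{and}\qquad\tr\Lambda+\|A\circ Y\|^2\leq2\pi\surp(G).$$
\end{lemma}

\begin{proof}
Let $Y$ minimize $F(Y)=\langle A,Y\rangle+\|A\circ Y\|^2$ among positive semidefinite matrices with unit diagonal. Hyperplane rounding gives a random $\phi\in\{-1,1\}^V$ with $\mathbb E\,\phi(x)\phi(y)=\frac2\pi\arcsin Y_{xy}$. As $\arcsin t\leq t+t^2$ on $[-1,1]$, it follows from (\ref{eq:surplus}) that $F(Y)\geq-2\pi\surp(G)$.

The gradient of $F$ at $Y$ is $B=A+2A\circ Y$, so $Y$ also minimizes $\langle B,\cdot\rangle$ on the same convex set. This semidefinite program is strictly feasible. By duality, there is a diagonal $\Lambda$ with $B+\Lambda\succeq0$ and
$$\tr\Lambda=-\langle B,Y\rangle=-F(Y)-\|A\circ Y\|^2.$$
Finally, $\Lambda\succeq0$ because $B$ has zero diagonal.
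\end{proof}

In the rest of this section and in the next one, $G$ runs through a sequence of graphs, and asymptotic notation refers to this sequence. A \emph{model} of $G$ is a matrix $M\succeq0$ such that
$$\|M-A\|^2=o(m)\qquad\mbox{and}\qquad|M_{xy}|\leq3\mbox{ for }x\neq y.$$
The model is \emph{strong} if also $\sum_xM_{xx}^3=o(m)$.

\begin{lemma}\label{lemma:model}
If $\surp(G)=o(m^{3/4})$ or $|\lambda_n|=o(d^{1/2})$, then $G$ has a model. If $\surp(G)=o(m^{2/3})$ or $|\lambda_n|=o(d^{1/3})$, then $G$ has a strong model.
\end{lemma}

\begin{proof}
Under the assumptions on $\lambda_n$, take $M=A+|\lambda_n|I$ and recall that $|\lambda_n|\geq1$.

Otherwise, let $s=\surp(G)$, apply Lemma \ref{lemma:certificate}, and let $\eta\in(0,1)$. Let $U$ be the set of vertices with $\Lambda_{xx}>2\pi s/(\eta\sqrt m)$. Then $|U|\leq\eta\sqrt m$. Applying (\ref{eq:surplus}) to $\one_U-\eta\one_V$ gives
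$$-4s\leq e(U,U)-2\eta\,e(U,V)+2\eta^2m,$$
so $2e(U,V)\leq3\eta m+4s/\eta$. Obtain $M$ from $A+2A\circ Y+\Lambda$ by setting the rows and columns in $U$ to zero. Then $M\succeq0$, its off-diagonal entries have absolute value at most $3$, and
$$\sum_{x\neq y}(M_{xy}-A_{xy})^2\leq8\pi s+3\eta m+\frac{4s}{\eta},\qquad \sum_xM_{xx}^j\leq\frac{(2\pi s)^j}{(\eta\sqrt m)^{j-1}}\quad(j=2,3).$$
Both statements follow by letting $\eta$ tend to $0$ sufficiently slowly.
\end{proof}

Given a model, choose vectors $u_x$ with $\langle u_x,u_y\rangle=M_{xy}$, and let $\cH$ be their span. For $\phi\in[-1,1]^V$, define
$$X_\phi=\sum_x\phi(x)\,u_xu_x^T,\qquad T_\phi=\sum_x\phi(x)\,u_x\otimes u_x\otimes u_x.$$
All estimates below are uniform in $\phi,\psi\in[-1,1]^V$.

\begin{claim}\label{claim:powers}
We have $\sum_{x,y}|M_{xy}^2-A_{xy}|=o(m)$, and hence $\langle X_\phi,X_\psi\rangle=\phi^TA\psi+o(m)$. If the model is strong, then also $\sum_{x,y}|M_{xy}^3-A_{xy}|=o(m)$, and hence $\langle T_\phi,T_\psi\rangle=\phi^TA\psi+o(m)$.
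\end{claim}

\begin{proof}
Let $a\in\{0,1\}$. Then $|t^2-a|=|t-a||t+a|$ for all $t$, and $|t^3-a|\leq|t-a|(4|t|+a)$ for $|t|\leq3$. Now use the Cauchy--Schwarz inequality and $\|M\|=O(\sqrt m)$. In the cubic sum, the diagonal contributes $o(m)$ by definition. Finally, $\langle X_\phi,X_\psi\rangle=\sum\phi(x)\psi(y)M_{xy}^2$ and $\langle T_\phi,T_\psi\rangle=\sum\phi(x)\psi(y)M_{xy}^3$.
\end{proof}

If $\phi$ is the indicator of a set, then $X_\phi\succeq0$. So we already obtain the following.

\begin{corollary}\label{cor:CS}
If $G$ has a model, then for fixed $k$, every $k\times k$ profile of $G$ is within $o(1)$ of $\CS$.
\end{corollary}

\section{The inverse theorem}\label{sect:inverse}

In this section, we assume that $G$ has a strong model and prove Theorem \ref{thm:inverse}.

\medskip
\noindent\textbf{Proof outline.} Since $A\circ A=A$, the vectors $u_x$ and $u_x\otimes u_x$ have almost the same pairwise inner products. This gives an isometry $C:\cH\to\cH\otimes\cH$ which copies the vectors $u_x$ on average. The no-broadcasting theorem of Barnum, Caves, Fuchs, Jozsa and Schumacher \cite{BCFJS} says that only commuting families of quantum states can be copied. We prove a robust statement of this kind, with errors independent of $\dim\cH$, using that $T_\phi$ is symmetric in all three factors. We then apply $C$ repeatedly to make $r$ copies, and read off one vertex from each copy. The resulting $r$-tuples are the required cliques.

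\medskip

Write $Y\approx Z$ if $\|Y-Z\|=o(\sqrt m)$. This relation is preserved under multiplication by matrices of bounded operator norm. Put $R=X_{\one_V}$ and $T=T_{\one_V}$, and note that $R$ is positive definite on $\cH$. By Claim \ref{claim:powers}, all $X_\phi$ and $T_\phi$ have norm $O(\sqrt m)$.

We identify $T_\phi$ with the linear map $\sum_x\phi(x)(u_x\otimes u_x)u_x^T$ from $\cH$ to $\cH\otimes\cH$. For a linear map $L$ defined on $\cH$, we write $L^{(i)}$ for its action on the $i$-th factor of a tensor product. Thus
$$L^{(1)}T=(L\otimes I)T,\qquad L^{(2)}T=(I\otimes L)T,\qquad L^{(3)}T=TL^T.$$

\begin{lemma}\label{lemma:isometry}
There is an isometry $C:\cH\to\cH\otimes\cH$ such that $T_\phi\approx CX_\phi$ for all $\phi$.
\end{lemma}

\begin{proof}
Let $Z$ be the off-diagonal part of $M\circ M-M$. Then $|Z_{xy}|\leq4|M_{xy}-A_{xy}|$, so $\|Z\|=o(\sqrt m)$. Let $Z_+$ be the positive part of $Z$ in its spectral decomposition, and let $P=\diag(M_{xx}^2)+Z_+$. Then $P\succeq0$ and $M\circ M\preceq M+P$.

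Choose vectors $p_x$ with Gram matrix $P$. The last inequality says that $(u_x,p_x)\mapsto u_x\otimes u_x$ extends to a linear contraction. So $u_x\otimes u_x=C'u_x+C''p_x$ for some contractions $C'$ and $C''$. Hence,
$$\|T_\phi-C'X_\phi\|^2\leq\Big\|\sum_x\phi(x)p_xu_x^T\Big\|^2=\sum_{x,y}\phi(x)\phi(y)P_{xy}M_{xy}\leq\sum_xM_{xx}^3+\|Z\|\|M\|=o(m).$$
Together with Claim \ref{claim:powers}, this gives $\|C'X_\phi\|^2=\|X_\phi\|^2+o(m)$. Take a polar decomposition $C'=CD$, where $C$ is an isometry and $0\preceq D\preceq I$. As $(I-D)^2\preceq I-D^2$,
$$\|CX_\phi-C'X_\phi\|^2\leq\|X_\phi\|^2-\|C'X_\phi\|^2=o(m).$$
Thus $T_\phi\approx C'X_\phi\approx CX_\phi$.
\end{proof}

Next, we define the matrices used to read off a vertex. Work in an orthonormal eigenbasis of $R$, with eigenvalues $\rho_i>0$, and let
$$(E_\phi)_{ij}=\frac{\rho_i+\rho_j}{\rho_i^2+\rho_j^2}\,(X_\phi)_{ij}.$$
Write $E_x$ for $E_\phi$ when $\phi$ is the indicator of $x$, so that $E_\phi=\sum_x\phi(x)E_x$. The definition gives $E_\phi R^2+R^2E_\phi=X_\phi R+RX_\phi$. In other words, $(X_\phi-E_\phi R)R$ is antisymmetric, and so
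\begin{equation}\label{eq:normal}
\langle X_\phi-E_\phi R,\,SR\rangle=0\qquad\mbox{for every symmetric }S.
\end{equation}

\begin{claim}\label{claim:povm}
We have $E_x\succeq0$ and $\sum_xE_x=I$. In particular, $\|E_\phi\|_{\mathrm{op}}\leq1$.
\end{claim}

\begin{proof}
The identity follows from $X_{\one_V}=R$. For positivity, it is enough to show that the matrix with entries $(\rho_i+\rho_j)/(\rho_i^2+\rho_j^2)$ is positive semidefinite. This is a case of a theorem of Kwong \cite{Kwong}, and can be seen as follows. From $\rho=\frac2\pi\int_0^\infty\frac{\rho^2}{\rho^2+t^2}\,dt$, we get
$$\frac{\rho_i+\rho_j}{\rho_i^2+\rho_j^2}=\frac2\pi\int_0^\infty\left(t^2+\frac{2\rho_i^2\rho_j^2}{\rho_i^2+\rho_j^2}\right)\frac{dt}{(\rho_i^2+t^2)(\rho_j^2+t^2)}.$$
The integrand is a positive semidefinite matrix, because $1/(\rho_i^2+\rho_j^2)=\int_0^\infty e^{-s\rho_i^2}e^{-s\rho_j^2}\,ds$.
\end{proof}

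The next lemma is the key step.

\begin{lemma}\label{lemma:rigid}
For all $\phi$, we have
$$X_\phi\approx E_\phi R\approx RE_\phi\qquad\mbox{and}\qquad E_\phi^{(i)}T\approx CE_\phi R\quad(i=1,2,3).$$
\end{lemma}

\begin{proof}
Write $X=X_\phi$, $E=E_\phi$ and $\gamma=\|X-ER\|=\|X-RE\|$, so $\gamma=O(\sqrt m)$. By Lemma \ref{lemma:isometry}, $T_\phi-E^{(3)}T\approx C(X-RE)$. Since $T_\phi$ and $T$ are symmetric tensors, $\|T_\phi-E^{(i)}T\|$ does not depend on $i$. Taking $i=1$, we obtain
$$\|CX-(E\otimes I)CR\|=\gamma+o(\sqrt m).$$
Now write
$$CX-(E\otimes I)CR=C(X-ER)+\big(CER-(E\otimes I)CR\big).$$
The two summands are orthogonal, by (\ref{eq:normal}) with $S=E-C^T(E\otimes I)C$. The first has norm $\gamma$, so the second has squared norm $o(m)$. Thus $E^{(1)}T\approx CER$.

The same argument gives $E^{(2)}T\approx CER$. Hence $E^{(1)}T\approx E^{(2)}T$, and the symmetry of $T$ then implies $E^{(1)}T\approx E^{(3)}T$. This proves the second statement.

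We also have $E^{(3)}T\approx CRE$. As $C$ is an isometry, it follows that $ER\approx RE$. Finally,
$$(X-ER)_{ij}=\left(\frac{\rho_i^2+\rho_j^2}{\rho_i+\rho_j}-\rho_j\right)E_{ij}=\frac{\rho_i}{\rho_i+\rho_j}\,(RE-ER)_{ij},$$
so $\gamma\leq\|RE-ER\|=o(\sqrt m)$.
\end{proof}

Define isometries $C_j:\cH\to\cH^{\otimes j}$ by $C_1=I$ and $C_{j+1}=(C_j\otimes I)C$.

\begin{claim}\label{claim:copies}
For fixed $1\leq i\leq j$ and all $\phi$, we have $E_\phi^{(i)}C_jR\approx C_jE_\phi R$.
\end{claim}

\begin{proof}
Write $E=E_\phi$. We use induction on $j$, the case $j=1$ being trivial. By Lemma \ref{lemma:rigid} and $T\approx CR$,
$$E^{(j+1)}C_{j+1}R=(C_j\otimes I)(I\otimes E)CR\approx C_{j+1}ER.$$
For $i\leq j$, let $L=E^{(i)}C_j-C_jE$. Then $\|L\|_{\mathrm{op}}\leq2$, and $LR\approx0$ by induction. So $L^{(3)}T\approx CRL^T\approx0$. By the symmetry of $T$, also $(L\otimes I)CR\approx L^{(1)}T\approx0$. Therefore,
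$$E^{(i)}C_{j+1}R\approx(C_j\otimes I)(E\otimes I)CR\approx C_{j+1}ER,$$
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
If the theorem fails for some $r$ and $\eps$, then by Lemma \ref{lemma:model} there is a sequence of counterexamples with a strong model. For $\mathbf x=(x_1,\dots,x_r)\in V^r$, let
$$w(\mathbf x)=\langle C_rR,\,(E_{x_1}\otimes\dots\otimes E_{x_r})C_rR\rangle.$$
This is nonnegative by Claim \ref{claim:povm}. For $i\neq j$,
\begin{equation}\label{eq:marginal}
\sum_{\mathbf x}w(\mathbf x)\phi(x_i)\psi(x_j)=\langle E_\phi^{(i)}C_rR,\,E_\psi^{(j)}C_rR\rangle=\langle X_\phi,X_\psi\rangle+o(m)=\phi^TA\psi+o(m).
\end{equation}
Here the first equality uses $\sum_xE_x=I$, the second uses Claim \ref{claim:copies} and Lemma \ref{lemma:rigid}, and the third is Claim \ref{claim:powers}.

Average (\ref{eq:marginal}) over a uniformly random $\phi=\psi\in\{-1,1\}^V$. As $\tr A=0$, the tuples with $x_i=x_j$ have total weight $o(m)$. So (\ref{eq:marginal}) remains true if we discard all tuples with a repeated vertex. Let $w_K$ be the total weight of the orderings of $K$, divided by $r(r-1)$. Take $\phi=\one_U$ and $\psi=\one_{U'}$ in (\ref{eq:marginal}) and average over the pairs $i\neq j$. This gives $\sum_Kw_Ke_K(U,U')=e(U,U')+o(m)$, uniformly in $U$ and $U'$, a contradiction.
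\end{proof}

\begin{corollary}\label{cor:CP}
If $\surp(G)=o(m^{2/3})$ or $|\lambda_n|=o(d^{1/3})$, then for fixed $k$, every $k\times k$ profile of $G$ is within $o(1)$ of $\CP$.
\end{corollary}

\begin{proof}
Fix $r$. By Theorem \ref{thm:inverse}, every profile of $G$ is within $o(1)$ of a convex combination of profiles of $K_r$. Each of these has the form $(vv^T-\diag(v))/(r(r-1))$, where $v\geq0$ has sum $r$. So it is within $1/(r-1)$ of $\CP$. As $r$ is arbitrary, we are done.
\end{proof}

\section{The construction}\label{sect:construction}

In this section, we prove the following.

\begin{theorem}\label{thm:construction}
Let $Q\in\CS$ be a profile and let $\eps>0$. For every sufficiently large power $q$ of $2$, there is a graph with $n=\Theta(q^3)$, $m=\Theta(q^6)$ and $|\lambda_n|=O(q)$ that has a profile within $\eps$ of $Q$. The implied constants depend only on $Q$ and $\eps$.
\end{theorem}

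There are three steps. We first find a fixed signed graph with the right profile, whose smallest eigenvalue beats that of a random signing by a large constant factor. We then trade its signs for a family of zero-one matrices. Finally, we amplify the constant gain to a polynomial one.

\subsection{Signed graphs}

A \emph{signed graph} is a nonzero symmetric matrix $S$ with zero diagonal and entries in $\{0,1,-1\}$. Its underlying graph has adjacency matrix $S\circ S$.

\begin{lemma}\label{lemma:signed}
Let $Q\in\CS$ be a profile and let $\eps>0$. There are an $N\times N$ signed graph $S$ and $\lambda\in\{1,2,4,\dots\}$ such that $S+\lambda I\succeq0$, $\lambda^2N\leq\eps\|S\|^2$, and the underlying graph has a profile within $\eps$ of $Q$.
\end{lemma}

\begin{proof}
Approximate $Q$ by $(\tr(X_aX_b))_{a,b}$, where the $X_a\succeq0$ have rational eigenvalues. After scaling, the eigenvalues are integers. Then $X_a=\sum_{i\in I_a}\xi_i\xi_i^T$ for some unit vectors $\xi_1,\dots,\xi_\ell$ and a partition $[\ell]=I_1\cup\dots\cup I_k$. Put $g_{ij}=\langle\xi_i,\xi_j\rangle$. Repeating every vector $t$ times multiplies $\ell$ by $t$ and $\sum g_{ij}^2$ by $t^2$. So we may assume that $\ell\leq\frac\eps{20}\sum_{i\neq j}g_{ij}^2$, and that the profile proportional to
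$$\Big(\sum_{i\in I_a,\,j\in I_b,\,i\neq j}g_{ij}^2\Big)_{a,b}$$
is within $\eps/2$ of $Q$.

By Paley's construction \cite{Paley} and the prime number theorem for primes $3$ modulo $4$, there are Hadamard matrices of order $(1+o(1))x$ as $x\to\infty$. Let $h\to\infty$. For each $e\subset[\ell]$ of size one or two, we choose the order $h_e$ of a Hadamard matrix. First take $h_{\{i,j\}}=(1+o(1))h/|g_{ij}|$ if $g_{ij}\neq0$, and $h_{\{i,j\}}=1$ otherwise. Then choose large values $h_{\{i\}}$ such that the products $P_i=\prod_{e\ni i}h_e$ all equal $(1+o(1))P$ for a common $P$.

Let $H_e$ be an orthogonal matrix of order $h_e$ with entries $\pm h_e^{-1/2}$. Let $B_i$ be the tensor product, over all $e$, of $H_e$ if $i\in e$ and of the identity of order $h_e$ if $i\notin e$. These are orthogonal matrices of the same order $s$. For $i\neq j$, the factor of $B_i^TB_j$ indexed by $e$ is the identity unless $e$ contains exactly one of $i,j$. So every nonzero entry of $B_i^TB_j$ equals $\pm h_{\{i,j\}}/\sqrt{P_iP_j}$.

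Put $\mu=P/h$. Let $L$ be the $\ell\times\ell$ matrix with zero diagonal and
$$L_{ij}=\sgn(g_{ij})\frac{\sqrt{P_iP_j}}{h_{\{i,j\}}}=(1+o(1))\mu g_{ij}\qquad(i\neq j).$$
The block matrix $S=(L_{ij}B_i^TB_j)_{i,j}$ is then a signed graph of order $N=\ell s$. Its block $(i,j)$ has $sL_{ij}^2$ nonzero entries, which gives the required profile for large $h$.

The matrix $S$ is orthogonally similar to $L\otimes I$. As $(g_{ij})\succeq0$ has unit diagonal, the smallest eigenvalue of $S$ is at least $-2\mu$ for large $h$. It is at most $-1$, as for any signed graph. Hence we can take $\lambda\leq4\mu$, and then $\lambda^2N\leq16\mu^2\ell s\leq\eps\|S\|^2$.
\end{proof}

\subsection{Removing the signs}

Let $q$ be a power of $2$, and let $\chi(t)=(-1)^{\mathrm{Tr}(t)}$, where $\mathrm{Tr}:\F_q\to\F_2$ is the trace. The map $t\mapsto\sqrt t$ is additive on $\F_q$. For $c\in\F_q\setminus\{0\}$ and $s,t\in\F_q^\ell$, summing first over $x$ gives
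\begin{equation}\label{eq:gauss}
\sum_{x,y\in\F_q^\ell}\chi(c\,x\cdot y+s\cdot x+t\cdot y)=q^\ell\chi(s\cdot t/c).
\end{equation}
This is the familiar computation for Maiorana--McFarland bent functions \cite{McFarland}. The next lemma lets us prescribe the signs on the right-hand side. Below, ``linear'' means $\F_2$-linear.

\begin{lemma}\label{lemma:signs}
Let $\Gamma=\F_2^b$. For every sufficiently large power $q$ of $2$, there is an injective linear map $c:\Gamma\to\F_q$ with the following property. For every $\sigma:\Gamma\setminus\{0\}\to\{-1,1\}$ there is a linear map $a:\Gamma\to\F_q$ such that $\chi(a(\kappa)^2/c(\kappa))=\sigma(\kappa)$ for all $\kappa\neq0$.
\end{lemma}

\begin{proof}
Let $a_0(\kappa)=\sum\kappa_is_i$ and $c(\kappa)=\sum\kappa_it_i$, where the $s_i$ and $t_i$ are indeterminates. Every nonempty sum of the rational functions $a_0(\kappa)^2/c(\kappa)$ over distinct $\kappa\neq0$ is nonzero, because they have distinct poles. For large $q$, we can substitute elements of $\F_q$ so that no denominator and none of these sums vanishes. The resulting elements $a_0(\kappa)^2/c(\kappa)$ are linearly independent over $\F_2$. Every linear functional on $\F_q$ has the form $t\mapsto\mathrm{Tr}(\tau t)$, so some $\tau$ satisfies $\chi(\tau a_0(\kappa)^2/c(\kappa))=\sigma(\kappa)$ for all $\kappa\neq0$. Take $a=\sqrt\tau\,a_0$.
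\end{proof}

Let $\Phi$ be a function from $\Gamma=\F_2^b$ to the symmetric $N\times N$ zero-one matrices, where ones on the diagonal are allowed. Its Fourier coefficients are the matrices $\widehat\Phi(\kappa)=|\Gamma|^{-1}\sum_\omega(-1)^{\kappa\cdot\omega}\Phi(\omega)$. We call $\Phi$ a \emph{template} if $0\preceq\widehat\Phi(0)\preceq I$ and every $\widehat\Phi(\kappa)$ is semidefinite, with a sign that may depend on $\kappa$.

\begin{lemma}\label{lemma:template}
Let $S$ be an $N\times N$ signed graph with $S+\lambda I\succeq0$, where $\lambda\in\{1,2,4,\dots\}$. Then there is a template $\Phi$ such that $\widehat\Phi(0)$ is a positive multiple of $S\circ S+(2\lambda^2+\lambda)I$.
\end{lemma}

\begin{proof}
Write $\lambda=2^{b-1}$, let $\Gamma=\F_2^b\times\F_2^b$, and let $D=\{(x,y)\in\Gamma:x\cdot y=0\}$. By (\ref{eq:gauss}) with $q=2$, we have $|D|=2\lambda^2+\lambda$, and every nontrivial character of $\Gamma$ has sum $\pm\lambda$ over $D$. Let
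$$\Psi(\omega)=\one_D(\omega)\,I+\one_{\{0\}}(\omega)\,S\circ S.$$
Then
$$|\Gamma|\widehat\Psi(0)=S\circ S+(2\lambda^2+\lambda)I\succeq(S+\lambda I)\circ(S+\lambda I)\succeq0.$$
For $\kappa\neq0$, we have $|\Gamma|\widehat\Psi(\kappa)=S\circ S\pm\lambda I$, which agrees with $\pm(S+\lambda I)$ up to the signs of the off-diagonal entries. So there are signs $\sigma_{ij}(\kappa)=\sigma_{ji}(\kappa)$, with $\sigma_{ii}(\kappa)=1$, such that the matrix $(\sigma_{ij}(\kappa)\widehat\Psi(\kappa)_{ij})_{i,j}$ is semidefinite. We now enlarge $\Gamma$ to produce these signs.

By Lemma \ref{lemma:signs}, there are $q$, $c$ and linear maps $a_{ij}$, $i<j$, with $\chi(a_{ij}(\kappa)^2/c(\kappa))=\sigma_{ij}(\kappa)$. Let $\ell=\binom N2$, and index the coordinates of $\F_q^\ell$ by the pairs $i<j$. Define linear maps $v_i,v_i':\Gamma\to\F_q^\ell$ as follows: coordinate $(i,j)$ of both $v_i$ and $v_j'$ is $a_{ij}$, and all other coordinates are zero. Then $v_i\cdot v_j'=a_{ij}^2$ if $i<j$, and $v_i\cdot v_j'=0$ otherwise.

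For $i,j\in[N]$ and $x,y\in\F_q^\ell$, there is a unique $\theta_{ij}(x,y)\in\Gamma$ such that for all $\kappa$,
$$(-1)^{\kappa\cdot\theta_{ij}(x,y)}=\chi\big(c\,x\cdot y+(v_i+v_j)\cdot x+(v_i'+v_j')\cdot y\big).$$
Here and below, the linear maps are evaluated at $\kappa$, so the right-hand side is a character of $\Gamma$. Define $\Psi'$ on $\Gamma\times\F_q^\ell\times\F_q^\ell$ by
$$\Psi'(\omega,x,y)_{ij}=\Psi(\omega+\theta_{ij}(x,y))_{ij}.$$
Its values are symmetric zero-one matrices. Consider its Fourier coefficient at the character $(-1)^{\kappa\cdot\omega}\chi(s\cdot x+t\cdot y)$. If $\kappa=0$, this is $\widehat\Psi(0)$ for $s=t=0$, and zero otherwise. If $\kappa\neq0$, then by (\ref{eq:gauss}) its $(i,j)$ entry is
$$q^{-\ell}\chi\left(\frac{(s+v_i+v_j)\cdot(t+v_i'+v_j')}{c}\right)\widehat\Psi(\kappa)_{ij}=q^{-\ell}\chi(s\cdot t/c)\,z_iz_j\,\sigma_{ij}(\kappa)\widehat\Psi(\kappa)_{ij},$$
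where $z_i=\chi((s\cdot v_i'+t\cdot v_i)/c)$. Hence all Fourier coefficients of $\Psi'$ are semidefinite.

Finally, add a variable $\omega'\in\F_2^{b'}$, and let $\Phi$ equal $\Psi'$ when $\omega'=0$ and zero otherwise. Every Fourier coefficient of $\Phi$ is $2^{-b'}$ times one of $\Psi'$. For large $b'$, we have $\widehat\Phi(0)\preceq I$.
\end{proof}

\subsection{Amplification}

The last step is modelled on Denniston's construction \cite{Denniston}, which also uses a binary quadratic form in characteristic two. We add a linear term, which allows us to choose the sign of each Fourier component separately.

\begin{lemma}\label{lemma:amplify}
Let $\Phi$ be a fixed template on $\Gamma$. For every sufficiently large power $q$ of $2$, there is a graph with $|\lambda_n|=O(q)$ and with $N$ vertex classes of size $q^3|\Gamma|$, in which every vertex of class $i$ has exactly
$$(q^3-q^2)|\Gamma|\,\widehat\Phi(0)_{ij}+(q^2|\Gamma|-1)\,I_{ij}$$
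neighbours in class $j$.
\end{lemma}

\begin{proof}
For $\kappa\neq0$, choose a sign $\sigma(\kappa)$ with $\sigma(\kappa)\widehat\Phi(\kappa)\succeq0$. Let $a$ and $c$ be given by Lemma \ref{lemma:signs}. For $\kappa\in\Gamma$ and $g=(x,y,z)\in\F_q^3$, put
$$f_\kappa(g)=\chi\left(\frac{c(\kappa)xy}{z}+\frac{a(\kappa)(x+y)}{\sqrt z}\right)\mbox{ if }z\neq0,\qquad f_\kappa(g)=0\mbox{ if }z=0.$$
If $z\neq0$, there is a unique $\theta(g)\in\Gamma$ such that $f_\kappa(g)=(-1)^{\kappa\cdot\theta(g)}$ for all $\kappa$.

The vertex set is $[N]\times\F_q^3\times\Gamma$, and the first coordinate gives the class. Let $(i,g,\omega)$ and $(j,g',\omega')$ be distinct vertices, and let $z,z'$ be the last coordinates of $g,g'$. We join them if
\begin{itemize}
\item $z\neq z'$ and $\Phi(\omega+\omega'+\theta(g+g'))_{ij}=1$, or
\item $z=z'$ and $i=j$.
\end{itemize}
Summing over $\omega'$ gives the stated numbers of neighbours.

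Let $F_\kappa=(f_\kappa(g+g'))_{g,g'}$, and let $e_\kappa$ be the vector $((-1)^{\kappa\cdot\omega})_{\omega\in\Gamma}$. By Fourier inversion,
\begin{equation}\label{eq:decomposition}
A+I=\Big(\widehat\Phi(0)\otimes J+(I-\widehat\Phi(0))\otimes(J-F_0)\Big)\otimes J+\sum_{\kappa\neq0}\widehat\Phi(\kappa)\otimes F_\kappa\otimes e_\kappa e_\kappa^T.
\end{equation}
The matrix $J-F_0$ is the indicator of $z=z'$, so the first term is positive semidefinite.

Let $\kappa\neq0$, $a=a(\kappa)$ and $c=c(\kappa)$. The eigenvalues of $F_\kappa$ are the sums $\sum_gf_\kappa(g)\chi(sx+ty+\zeta z)$, where $s,t,\zeta\in\F_q$. By (\ref{eq:gauss}), such a sum equals
$$q\sum_{z\neq0}\chi\left(\frac zc\Big(s+\frac a{\sqrt z}\Big)\Big(t+\frac a{\sqrt z}\Big)+\zeta z\right)=q\,\sigma(\kappa)\sum_{z\neq0}\chi\left(\frac{stz+a(s+t)\sqrt z}{c}+\zeta z\right).$$
The last summand is an additive character of $z$, so the last sum is $q-1$ or $-1$. Thus $\sigma(\kappa)F_\kappa\succeq-qI$. Since $\sigma(\kappa)\widehat\Phi(\kappa)\succeq0$, each of the boundedly many remaining terms in (\ref{eq:decomposition}) has smallest eigenvalue at least $-O(q)$.
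\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
Apply Lemma \ref{lemma:signed} with $\eps/8$, and then Lemmas \ref{lemma:template} and \ref{lemma:amplify}. The resulting graphs have the required $n$, $m$ and $\lambda_n$. As $q\to\infty$, the profile of their $N$ classes tends to the profile proportional to $S\circ S+(2\lambda^2+\lambda)I$. The entries of the second summand have sum at most $3\lambda^2N\leq\frac{3\eps}8\|S\|^2$, so it changes the profile by at most $\frac{6\eps}8$. Merging the classes according to the partition from Lemma \ref{lemma:signed} gives a profile within $\frac{7\eps}8+o(1)$ of $Q$.
\end{proof}

\section{The four exponents}\label{sect:four}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:eigen}]
We start with the lower bounds. If $Q\in\CP$, they are the Edwards bound and $|\lambda_n|\geq1$. If $Q\in\CS\setminus\CP$, let $\eps_0$ be the distance from $Q$ to $\CP$. A sequence of graphs violating either bound would then contradict Corollary \ref{cor:CP}. If $Q\in\PSD\setminus\CS$, let $\eps_0$ be the distance to $\CS$, and use Lemma \ref{lemma:model} and Corollary \ref{cor:CS} in the same way. If $Q\notin\PSD$, take $v\in[-1,1]^k$ with $\eps_0:=-v^TQv>0$. The function $\phi$ that equals $v(a)$ on $V_a$ satisfies $\phi^TA\phi\leq-2(\eps_0-\eps)m$, and both bounds follow from (\ref{eq:surplus}).

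For the upper bounds, it is enough to find graphs with a profile within $\eps/2$ of $Q$, with $m=\Theta(n^2)$ and $|\lambda_n|=O(n^{2\alpha(Q)-1})$, for a sequence $n\to\infty$ with bounded consecutive ratios. Indeed, we can then apply (\ref{eq:surplus}) and Lemma \ref{lemma:padding}.

If $Q=\sum_iv_iv_i^T$ with $v_i\geq0$, take disjoint cliques, the $i$-th of which has $\lfloor tv_i(a)\rfloor$ vertices in $V_a$, and let $t\to\infty$. If $Q\in\CS\setminus\CP$, use Theorem \ref{thm:construction}. In the other two cases, take $k$ parts of size $t$, and join vertices in $V_a$ and $V_b$ independently with probability $Q_{ab}$. With high probability, the profile is $Q+o(1)$ and $\|A-\mathbb EA\|_{\mathrm{op}}=O(\sqrt n)$; see \cite[Section 4.4]{Vershynin}. If $Q\succeq0$, then $\mathbb EA\succeq-I$, so $|\lambda_n|=O(\sqrt n)$. Otherwise, the bound $|\lambda_n|\leq n$ suffices.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pentagon}]
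For $\beta\leq1/2$ the condition holds for every graph, so assume $\beta>1/2$. Index the parts by $\mathbb Z_5$ and let $b(Q)=2\sum_aQ_{a,a+1}$. The condition says that $G$ has a profile $Q$ with $b(Q)\geq\beta$. By the previous proof, the exponent changes at the maxima of $b$ over the profiles in $\CP$, $\CS$ and $\PSD$.

The first maximum is $1/2$ by the Motzkin--Straus theorem \cite{MS}, since $C_5$ is triangle-free. Call the second maximum $\beta_0$. The matrix $(\cos^2(4\pi(a-a')/5))_{a,a'}$ is the Gram matrix of five rank-one projections; this example is from \cite{FGPRT}. It shows that $\beta_0\geq\frac45\cos^2(4\pi/5)=\frac{3+\sqrt5}{10}$.

By averaging over the symmetries of $C_5$, the last two maxima are attained by profiles $Q$ for which $5Q$ is circulant with first row $(x,y,z,z,y)$. Here $x+2y+2z=1$ and $b(Q)=2y$. Let $\tau=(1+\sqrt5)/2$. The eigenvalues of $5Q$ are $1$, $x+y/\tau-\tau z$ and
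$$x-\tau y+z/\tau=1-(2+\tau)y-(2-1/\tau)z.$$
So the third maximum is $2/(2+\tau)=1-1/\sqrt5$, attained only when $z=0$ and $x=\tau y$. It remains to show that this matrix is not in $\CS$. It is shown in \cite{LP} that it is not completely positive semidefinite, but we also need to exclude limits.

Suppose that along a sequence, the matrices $X_a\succeq0$ satisfy $\tr(X_a^2)\to1$, $\tr(X_aX_{a+1})\to1/\tau$ and $\tr(X_aX_{a+2})\to0$. Then
$$\|X_1-\tau X_2+\tau X_3-X_4\|^2\to2(\tau^2-\tau-1)=0.$$
Let $\|\cdot\|_{\tr}$ be the trace norm. By H\"older's inequality for Schatten norms,
$$\|X_aX_{a+2}\|_{\tr}^2\leq\|X_a\|\,\|X_{a+2}\|\,\tr(X_aX_{a+2})\to0.$$
Multiplying the first relation by $X_1$, we get $\|X_1^2-\tau X_1X_2\|_{\tr}\to0$. By symmetry and transposition, also $\|X_2^2-\tau X_1X_2\|_{\tr}\to0$. The Powers--St\o rmer inequality \cite{PS}, which states that $\|X-Y\|^2\leq\|X^2-Y^2\|_{\tr}$ for $X,Y\succeq0$, now gives $\|X_1-X_2\|\to0$. But $\|X_1-X_2\|^2\to2-2/\tau>0$.
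\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:undecidable}]
An algorithm for $\alpha$ would decide whether a nonnegative rational matrix lies in $\CS$. We show that this is impossible, using the correspondence from \cite{SV}.

Consider a finite two-player game in which the question sets of the players are disjoint. A quantum strategy consists of a square complex matrix $K$ with $\|K\|=1$ and, for each question $x$, complex positive semidefinite matrices $E_{xa}$ with $\sum_aE_{xa}=I$. On questions $x,y$, the players answer $a,b$ with probability $\tr(E_{xa}KE_{yb}K^*)$. By the singular value decomposition, we may assume $K\succeq0$. The \emph{value} of the game is the supremum of the winning probability. By \cite{MIP}, no algorithm distinguishes games of value $1$ from games of value at most $1/2$.

Fix a small absolute rational constant $\eta>0$. Let $B$ be a nonnegative symmetric matrix indexed by the question--answer pairs of both players. Call $B$ \emph{good} if $\sum_{a,b}B_{xa,x'b}\in[1,1+\eta]$ for all questions $x,x'$, and the winning probability computed formally from the numbers $B_{xa,yb}$ is at least $0.9$.

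Suppose the value is $1$, and take a strategy that wins with probability at least $0.9$. The Gram matrix of the matrices $K^{1/2}E_{xa}K^{1/2}$ is good, with all block sums equal to $1$. It lies in $\CS$, since complex matrices can be replaced by real ones of twice the size. Nonnegative diagonally dominant symmetric matrices lie in $\CP$. Adding a small one, we obtain a good matrix in $\CS$ with entries in $\frac1t\mathbb Z$, where $t$ is computable from the size of the game.

Conversely, suppose that some $B\in\CS$ is good. Choose $X_{xa}\succeq0$ whose Gram matrix is within $\eta$ of $B$, and let $R_x=\sum_aX_{xa}$. Then $\|R_x\|=1+O(\eta)$ and $\|R_x-R_{x'}\|=O(\sqrt\eta)$. We can write $X_{xa}=R_x^{1/2}E_{xa}R_x^{1/2}$ with $E_{xa}\succeq0$ and $\sum_aE_{xa}=I$. Then
$$\tr(X_{xa}X_{yb})=\tr(E_{xa}K_{xy}E_{yb}K_{xy}^T),\qquad K_{xy}=R_x^{1/2}R_y^{1/2}.$$
Use an eigenbasis of $R_x$ on the left and one of $R_y$ on the right. As $|\sqrt{\rho\rho'}-\rho|\leq|\rho'-\rho|$, we see that $\|K_{xy}-R_x\|\leq\|R_y-R_x\|$. So all $K_{xy}$ are within $O(\sqrt\eta)$ of a single matrix $K$ of norm $1$. For each $x,y$, the winning probability is a quadratic form in $K$ with eigenvalues in $[0,1]$. Hence the value is at least $0.9-O(\sqrt\eta)>1/2$.

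Testing the finitely many good matrices with entries in $\frac1t\mathbb Z$ for membership in $\CS$ would therefore distinguish the two cases.
\end{proof}

\section{Dense graphs}\label{sect:dense}

In this section, we prove Theorem \ref{thm:dense}. We need one more consequence of Lemma \ref{lemma:rigid}.

\begin{claim}\label{claim:commute}
If $G$ has a strong model, then $\|X_\phi X_\psi-X_\psi X_\phi\|=o(m)$ for all $\phi,\psi$.
\end{claim}

\begin{proof}
Operators acting on different factors commute. By Lemma \ref{lemma:rigid}, an operator $E_\phi$ applied directly to $T$ can be moved to any factor. Hence,
$$E_\phi^{(3)}E_\psi^{(3)}T\approx E_\psi^{(1)}E_\phi^{(3)}T\approx E_\psi^{(1)}E_\phi^{(2)}T\approx E_\phi^{(2)}E_\psi^{(3)}T\approx E_\psi^{(3)}E_\phi^{(3)}T.$$
As $T\approx CR$, this says that $RE_\psi E_\phi\approx RE_\phi E_\psi$. It remains to note that $\|X_\phi X_\psi-RE_\phi E_\psi R\|=o(m)$, again by Lemma \ref{lemma:rigid}.
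\end{proof}

We view an $n\times n$ matrix as a step function on $[0,1]^2$, and thus as an integral operator on $L^2[0,1]$. We use the following form of the compactness theorem for graph limits \cite{Lovasz}. Every sequence of graphs with $n\to\infty$ has a subsequence whose adjacency matrices, after relabelling the vertices, converge in operator norm to a symmetric measurable $W:[0,1]^2\to[0,1]$.

\begin{lemma}\label{lemma:graphon}
If $\surp(G)=o(n^{4/3})$ and $A\to W$, then $W=\sum_ip_i\one_{B_i\times B_i}$ almost everywhere, for at most countably many disjoint sets $B_i$ and numbers $p_i\in(0,\frac12]\cup\{1\}$.
\end{lemma}

\begin{proof}
We may assume $W\neq0$. Then $m=\Theta(n^2)$, so $G$ has a strong model $M$. We have $M\to W$ in operator norm, so $W$ is positive semidefinite.

We first split $W$ into pieces of rank one. The matrix $M\diag(\phi)M\diag(\psi)M$ has entries $u_x^TX_\phi X_\psi u_y$. By Claim \ref{claim:commute}, exchanging $\phi$ and $\psi$ changes it by a matrix of norm at most $\|M\|_{\mathrm{op}}\cdot o(m)=o(n^3)$. Now let $\phi,\psi:[0,1]\to[-1,1]$ be measurable, and regard them as multiplication operators. Apply the estimate to their averages over the $n$ intervals and pass to the limit. This gives $W\phi W\psi W=W\psi W\phi W$.

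As $W^{1/2}$ is injective on $(\ker W)^\perp$, the compact self-adjoint operators $W^{1/2}\phi W^{1/2}$ commute. One of them is $W$. Take a common orthonormal eigenbasis $v_1,v_2,\dots$ of $(\ker W)^\perp$. For $i\neq j$, we have $\int\phi v_iv_j=0$ for all $\phi$, so the supports $B_i$ of the $v_i$ are disjoint up to null sets. Thus $W(x,y)=\sum_iw_i(x)w_i(y)$, where $w_i$ is a multiple of $v_i$. As $0\leq W\leq1$, we may assume $0<w_i\leq1$ on $B_i$.

Now fix $i$, and write $w=w_i$ and $B=B_i$. Consider the step function
$$g=\frac{M\one_B}{\langle\one_B,M\one_B\rangle^{1/2}},$$
where the inner product is that of $L^2[0,1]$. Then $g\to w$ in $L^2$. Moreover, $g$ is uniformly bounded, because $M_{xx}=o(n)$ and the other entries of $M$ are bounded. The kernel $M(x,y)-g(x)g(y)$ is positive semidefinite by the Cauchy--Schwarz inequality, and hence so are its entrywise square and cube.

Expand these two powers and test them against a bounded function $\phi$ supported on $B$. By the definition of a model and Claim \ref{claim:powers}, the first three entrywise powers of $M$ differ from $A$ by $o(1)$ in $L^1([0,1]^2)$. Writing $I_j=\int\phi w^j$, we obtain in the limit
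$$I_1^2-I_2^2\geq0\qquad\mbox{and}\qquad I_1^2-3I_2^2+2I_3^2\geq0.$$
Take $\phi=w^2-cw$, with $c$ chosen so that $I_1=0$. The first inequality gives $\int\phi^2=I_2=0$, so $w$ is constant on $B$, say $w=\sqrt p$. With $\phi=\one_B$, the second inequality becomes $p(1-p)(1-2p)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
If the first statement fails for some $\eps$, there is a convergent sequence of counterexamples with surplus $o(n^{4/3})$. Apply Lemma \ref{lemma:graphon}. At most $2/\eps$ of the sets $B_i$ have measure at least $\eps/2$, and the others contribute at most $\eps/2$ to $\int W$. Approximate the large sets by disjoint unions of the $n$ intervals, and put the remaining vertices in one more part of density $0$. For large $n$ this partition has the required property, a contradiction.

The statements about the complement follow. Indeed, $\surp(\overline G)\leq2\disc^+(G)+n/4$ by \cite[Lemma 2.1]{JTY}. If $G$ is regular, then $\lambda_n(\overline G)=-1-\lambda_2(G)$, and we can use (\ref{eq:surplus}).

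For sharpness, apply Lemmas \ref{lemma:template} and \ref{lemma:amplify} to a single edge, with $\lambda=1$. This gives dense regular graphs with $|\lambda_n|=O(n^{1/3})$ and two classes of equal size, in which every vertex has a proportion $3/4+o(1)$ of its neighbours in its own class. So any limit $W$ has constant positive degree and an eigenvalue equal to half of this degree. If a kernel $\sum_ip_i\one_{B_i\times B_i}$ has constant degree, all its nonzero eigenvalues equal the degree. Hence, for small $\eps$, these graphs violate the conclusion. Their surplus is $O(n^{4/3})$. Their complements have $\lambda_2=O(n^{1/3})$, and so have positive discrepancy $O(n^{4/3})$ by the bound $\disc^+\leq\lambda_2n/2+d$ from \cite{RST}.
\end{proof}

\section{Concluding remarks}

In Theorem \ref{thm:dense}, the densities $1$ and $1/2$ are realized by cliques and by de Caen's graphs. We do not know whether any other positive density occurs.

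\begin{problem}
Let $0<p<1/2$. Are there quasirandom graphs of density $p+o(1)$ and surplus $o(n^{4/3})$?
\end{problem}

Theorem \ref{thm:inverse} approximates $G$ by cliques in cut norm, but it does not find a clique in $G$. So it gives no new bound on the surplus of $K_r$-free graphs, for which Yip \cite{Yip} proved the lower bound $m^{0.614-o(1)}$. It would be interesting to know whether the exponent $2/3$ is a lower bound there as well.

Finally, Corollary \ref{cor:undecidable} does not rule out explicit answers for small partitions. Our bounds place the constant in Corollary \ref{cor:pentagon} between $0.523$ and $0.553$.

\begin{problem}
Determine $\beta_0$.
\end{problem}

\end{document}
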